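\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title[Schr\"odinger maps of finite energy]{Existence, uniqueness and stability for one-dimensional Schr\"odinger maps of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

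\begin{abstract}
We show that the Schr\"odinger map equation, from the line or the circle into any compact K\"ahler manifold, has exactly one weak solution of bounded energy for each datum of finite energy. This includes the undamped Landau-Lifshitz equation, with or without anisotropy. We first compare two solutions one derivative below the energy space, assuming an $L^4$ bound on their gradients. A bootstrap over all scales then shows that every weak solution satisfies this bound. As a consequence, weak solutions conserve energy and depend continuously on their data in $H^1$.
\end{abstract}

\maketitle

{\small\textit{Mathematics Subject Classification ---} 35Q55, 35Q60, 35A02, 58E20}

\tableofcontents

\section{Introduction}
\subsection{Motivations}
Let $M$ be the line $\R$ or the circle $\T=\R/2\pi\mathbb Z$. In the absence of damping, the magnetization $u:\R\times M\to\mathbb S^2$ of a ferromagnetic wire obeys the Landau-Lifshitz equation
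\[
\partial_tu=u\times\big(\partial_x^2u-\nabla V(u)\big),
\]
where $V$ is the anisotropy. For $V=0$, the same equation governs the unit tangent of a vortex filament. Since $u\times{}$ is the complex structure of the sphere, this is a special case of the Schr\"odinger map equation
\begin{equation}\label{SM}\tag{SM}
\partial_tu=J(u)\big(D_x\partial_xu-\nabla V(u)\big)
\end{equation}
for maps into a K\"ahler manifold $(N,J)$. Its Hamiltonian is the energy
\[
E(u)=\int_M\Big(\frac12|\partial_xu|^2+V(u)\Big)\dd x .
\]

Global weak solutions of finite energy into $\mathbb S^2$ were obtained by Sulem, Sulem and Bardos \cite{SSB} as limits of spin chains. Whether such solutions are unique in dimension one has, to our knowledge, remained open since then, already for $N=\mathbb S^2$ and $V=0$. We refer to \cite{JS,dL} for discussions of this Cauchy problem.

The known uniqueness results ask for more than finite energy. The energy methods of \cite{DW,McG,SW} need at least $H^2$ in dimension one. Chang, Shatah and Uhlenbeck \cite{CSU}, see also \cite{NSVZ}, use a moving frame in the manner of Hasimoto \cite{Ha} to reduce \eqref{SM} on the line to a cubic Schr\"odinger equation. This reaches $H^1$ data, but only for solutions with additional space-time integrability. Rodnianski, Rubinstein and Staffilani \cite{RRS} proved global well-posedness in $H^2$, on the line for K\"ahler targets and on the circle for Riemann surfaces. Wang and Zhou \cite{WZ} proved global existence on the circle for general targets and smooth data. Jerrard and Smets \cite{JS} compare a weak solution $\T\to\mathbb S^2$ with a solution of class $H^3$. For easy-plane anisotropy, de Laire and Gravejat \cite{dLG} developed a local theory in the energy space for maps that avoid the poles.

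The reduction to a Schr\"odinger equation also shows where the difficulty lies. The new unknown $q$ has the regularity of $\partial_xu$, so it lies only in $L^\infty_tL^2_x$, and $|q|^2q$ is not a distribution. Unconditional uniqueness for the cubic equation is known from $H^{1/6}$ upwards \cite{Ka,GKO}, which corresponds to $u\in H^{7/6}$.

In this paper we prove uniqueness under the sole assumption of bounded energy, on the line and on the circle, for every compact K\"ahler target. We borrow the scheme that de Bouard, Hocquet and Prohl \cite{BHP} used for the stochastic Ericksen-Leslie system. They estimate the difference of two solutions one derivative below the energy space, assuming that the gradient of the map lies in $L^4_{t,x}$. For the solutions they construct, they derive this integrability from the energy by absorption, following Struwe \cite{St}. Uniqueness then makes the whole approximating sequence converge. Their estimates rest on parabolic dissipation and Ladyzhenskaya's inequality. Equation \eqref{SM} has no dissipation, and we use instead an $L^4$ inequality of Zygmund type. We must also carry out the absorption on an \emph{arbitrary} weak solution, for which the norm to be absorbed is not known to be finite.

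\medskip
\textbf{Organization of the paper.}
After fixing notation, we state Theorems \ref{thm:uniq} and \ref{thm:main} in Section \ref{sec:results} and outline the argument in Section \ref{sec:strategy}. Section \ref{sec:uniq} proves Theorem \ref{thm:uniq}, using a regularization whose estimates are established in Section \ref{sec:apriori}. Section \ref{sec:boot} contains the bootstrap. Section \ref{sec:conv} constructs solutions and completes the proof of Theorem \ref{thm:main}. A curvature computation is deferred to Appendix \ref{app}.

\subsection{Notation}
We embed $N$ isometrically in some $\R^\nu$ and let $n$ be its complex dimension. For $p\in N$, we write $P(p)$ for the orthogonal projection onto $T_pN$, and $\JJ(p)=J(p)P(p)$, which is an antisymmetric $\nu\times\nu$ matrix. Covariant derivatives along a map are denoted by $D_t,D_x$. The curvature is $R(Y,Z)=[\nabla_Y,\nabla_Z]-\nabla_{[Y,Z]}$, and we set
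\[
S(Y,Z)=R(Y,JZ),\qquad X=-J\nabla V .
\]
As $N$ is K\"ahler, $R(Y,Z)$ commutes with $J$ and $S$ is symmetric in $Y,Z$.

Functions on $\T$ are viewed as periodic functions on $\R$. We put $\delta_\eps f=f(\cdot+\eps)-f$ and $\psi_\eps=\eps^{-1}\psi(\cdot/\eps)$, and fix $0\le\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$. Convolutions act in $x$.

Spatial norms are written $|f|_{L^p}$. For a time interval $I$, the norm of $L^p(I\times M)$ is written $\|f\|_{L^p(I)}$. For $f$ defined on $[0,T]\times M$ we let
\begin{align*}
\|f\|_I&=\sup_{t\in I}|f(t)|_{L^2}+|I|^{-1/8}\|f\|_{L^4(I)},\\
[f]&=\sup\big\{|I|^{-1/8}\|f\|_{L^4(I)}:\ I\subset[0,T],\ 0<|I|\le1\big\}.
\end{align*}
A map or a section is called \emph{regular} if it is locally Lipschitz in $(t,x)$, together with all its $x$-derivatives. Unless stated otherwise, constants depend only on $N$, $V$ and an upper bound $E_*$ for the energy.

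\subsection{Assumption on the target and main results}\label{sec:results}

\begin{assumption}\label{ass}
$N$ is a compact K\"ahler manifold without boundary, and $V\in C^\infty(N)$ is nonnegative.
\end{assumption}

This is in force throughout. It implies $|\nabla V|^2\le CV$. Hence $\sqrt V$ is Lipschitz and $|X(u)|_{L^2}^2\le CE(u)$.

\begin{definition}\label{def}
A \emph{weak solution} on a compact interval $I$ is a continuous map $u:I\times M\to N$ with $\sup_{t\in I}E(u(t))<\infty$ such that, in the sense of distributions,
\begin{equation}\label{weak}
\partial_tu=\JJ(u)\partial_x^2u+X(u),
\end{equation}
where $\JJ(u)\partial_x^2u:=\partial_x(\JJ(u)\partial_xu)-(\partial_x\JJ(u))\partial_xu$. A global weak solution is a weak solution on every compact interval.
\end{definition}

For the sphere, $\JJ(u)\partial_x^2u=\partial_x(u\times\partial_xu)$, so this is the usual notion. No energy inequality is required. Since $L^1\subset H^{-1}$, equation \eqref{weak} bounds $\partial_tu$ in $L^\infty_tH^{-1}_x$, and interpolation gives
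\begin{equation}\label{holder}
|u(t)-u(s)|_{L^2}\le C|t-s|^{1/2},\qquad |t-s|\le1 .
\end{equation}
In particular, any distributional solution with essentially bounded energy has a representative as in Definition \ref{def}.

Smooth functions of $u$ are multipliers of $H^{\pm1}$. Mollifying in $x$ therefore proves the chain rule $\partial_t\Phi(u)=\mathrm d\Phi(u)\partial_tu$ for any bounded $u$ with $\partial_xu\in L^\infty_tL^2_x$ and $\partial_tu\in L^\infty_tH^{-1}_x$. As $\nabla J=0$, a weak solution thus satisfies, for every smooth function $\Phi$ on $N$,
\begin{equation}\label{chain}
\partial_t\Phi(u)=\partial_x\big(\mathrm d\Phi(J\partial_xu)\big)-\nabla^2\Phi(\partial_xu,J\partial_xu)+\mathrm d\Phi(X(u)).
\end{equation}

Our first result is conditional.

\begin{theorem}[Uniqueness criterion]\label{thm:uniq}
Let $u,\tilde u$ be weak solutions on $[0,T]$ with energies at most $E_*$, such that $u(0)-\tilde u(0)\in L^2$ and
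\begin{equation}\label{crit}
[\partial_xu]+[\partial_x\tilde u]\le L<\infty .
\end{equation}
Then, with $C=C(N,V,E_*,L)$,
\begin{equation}\label{lip}
|u(t)-\tilde u(t)|_{L^2}\le Ce^{C|t|}\,|u(0)-\tilde u(0)|_{L^2},\qquad t\in[0,T].
\end{equation}
\end{theorem}

The main theorem removes the condition.

\begin{theorem}[Unconditional well-posedness]\label{thm:main}
Let $M=\R$ or $\T$, and let $u_0\in H^1_{\mathrm{loc}}(M;N)$ have finite energy. There is a global weak solution $u$ of \eqref{SM} with $u(0)=u_0$, and it has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Every weak solution with datum $u_0$, on any interval containing $0$, coincides with $u$.
\item\label{P2} $E(u(t))=E(u_0)$ for all $t$, and $u-u_0\in C(\R;H^1)$.
\item\label{P3} $\|\partial_xu\|_{L^4(I)}\le C|I|^{1/8}$ whenever $|I|\le1$, with $C=C(N,V,E(u_0))$.
\item\label{P4} For two data of energy at most $E_*$ whose difference lies in $L^2$, the estimate \eqref{lip} holds for all $t\in\R$, with $C=C(N,V,E_*)$. If $|u_0^k-u_0|_{H^1}\to0$, then $|u^k(t)-u(t)|_{H^1}\to0$ locally uniformly in $t$.
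\item\label{P5} As the mesh $a$ tends to $0$, the piecewise affine interpolants $u^a$ of the spin chain \eqref{spin} converge to $u$ locally uniformly, and $\partial_xu^a(t)\to\partial_xu(t)$ in $L^2$ for every $t$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Vortex filaments]
Let $c_0:M\to\R^3$ be parametrized by arc length, with curvature in $L^2$. The binormal flow $\partial_tc=\partial_xc\times\partial_x^2c$, $c(0)=c_0$, has exactly one solution with $|\partial_xc|=1$ and $\partial_x^2c\in L^\infty_{\mathrm{loc}}(\R;L^2)$.
\end{corollary}

Indeed, $u=\partial_xc$ is a weak solution into $\mathbb S^2$ with $V=0$, and $c$ is recovered as $c_0+\int_0^tu\times\partial_xu\dd s$.

\subsection{Strategy of the proof of Theorem \ref{thm:main}}\label{sec:strategy}

\emph{Step 1: Regularization.}
We replace $u$ by its centre of mass $v$ at scale $\eps$, in the spirit of Karcher \cite{Kar}. The centre of mass is taken in normal coordinates corrected by a cubic curvature term. In these coordinates \eqref{SM} is a conservation law up to a quartic error. As a result, $v$ solves \eqref{SM} up to $\eps(h_\eps+h_\eps^3)$, where $h_\eps$ is an average of difference quotients of $u$ in which the scale $2^{-k}\eps$ has weight $2^{-k/2}$.

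\smallskip
\emph{Step 2: Bootstrap.}
In a frame along $v$, the component of $\partial_xu$ at scale $\eps$ solves a linear Schr\"odinger equation with a cubic source. Using the $L^4$ inequality on short intervals and summing, we bound it by $(1+[h_\eps])^{3/4}$. The use of time intervals that depend on the scale is familiar from \cite{BGT,KT}. The energy bounds the difference quotients at scale $2^{-k}\eps$ by $C2^{k/4}\eps^{-1/4}$, and this growth is beaten by the weights of Step 1. A weighted supremum over all scales is therefore finite. It can be absorbed because $3/4<1$, which gives \eqref{crit}.

\smallskip
\emph{Step 3: Approximation.}
The spin chain yields a weak solution with $E(u(t))\le E(u_0)$. Uniqueness and time reversal turn this into conservation of energy, from which the statements in the strong topology follow.

\section{Proof of uniqueness}\label{sec:uniq}

\subsection{Main dispersive inequality}
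For $B=0$ on the circle, the next estimate goes back to Zygmund \cite{Zy} and Bourgain \cite{Bo}. Here the matrices $B(t)$ need not commute, which is what allows general targets on the circle.

\begin{lemma}\label{lem:L4}
Let $I=[t_0,t_0+\delta]$ with $0<\delta\le1$, and let $B(t)$ be a measurable family of skew-Hermitian $n\times n$ matrices of operator norm at most $1$. If $q:I\to L^2(M;\C^n)$ is weakly continuous and
\[
\mathcal L_Bq:=\partial_tq-i(\partial_x+B(t))^2q=f_1+f_2,
\]
then, with $C$ independent of $B$ and $\delta$,
\begin{equation}\label{str}
\|q\|_I\le C\Big(|q(t_0)|_{L^2}+\int_I|f_1|_{L^2}\dd t+\delta^{1/8}\|f_2\|_{L^{4/3}(I)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We write the proof on $\T$. On $\R$, sums over frequencies become integrals.

Suppose first that $f_1=f_2=0$. Extend $B$ by zero, and $q$ as a solution. The Fourier coefficients of $q$ solve
\[
\dot a_\xi=(-i\xi^2-2\xi B+iB^2)a_\xi .
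\]
The matrix on the right is skew-Hermitian, so $|a_\xi|$ is constant. The $k$-th Fourier coefficient of $|q|^2$ is
\[
\rho_k=\sum_\xi e^{-i(2\xi k+k^2)t}b_{\xi,k},\qquad b_{\xi,k}:=e^{i(2\xi k+k^2)t}\langle a_{\xi+k},a_\xi\rangle .
\]
The part $-2\xi B+iB^2$ is common to the equations of $a_{\xi+k}$ and $a_\xi$, and cancels when we differentiate $b_{\xi,k}$. With $\beta_{\xi,k}=|a_{\xi+k}||a_\xi|$, we obtain
\[
|b_{\xi,k}|\le\beta_{\xi,k},\qquad|\dot b_{\xi,k}|\le2|k|\beta_{\xi,k}.
\]

Let $|k|>\delta^{-1/2}$. Take $0\le\chi\le1$ equal to $1$ on $I$, supported in an interval of length $3\delta^{1/2}$, with $|\dot\chi|\le\delta^{-1/2}\le|k|$. The sum $\sum_\xi(1+|\tau/k+2\xi|^2)^{-1}$ is bounded uniformly in $\tau$ and $k$. Plancherel's theorem in time and the Cauchy-Schwarz inequality thus give
\begin{align*}
\int_I|\rho_k|^2\dd t&\le C\int_\R\Big|\sum_\xi\widehat{\chi b_{\xi,k}}(\tau+2\xi k)\Big|^2\dd\tau\\
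&\le C\sum_\xi\int_\R\Big(1+\frac{\tau^2}{k^2}\Big)|\widehat{\chi b_{\xi,k}}(\tau)|^2\dd\tau\le C\delta^{1/2}\sum_\xi\beta_{\xi,k}^2 .
\end{align*}
These frequencies contribute at most $C\delta^{1/2}|q(t_0)|_{L^2}^4$ to $\|q\|^4_{L^4(I)}$. There are at most $3\delta^{-1/2}$ other frequencies, and each contributes at most $C\delta|q(t_0)|^4_{L^2}$. Hence the unitary propagator $\mathcal U(t)$ satisfies $\|\mathcal U(\cdot)q_0\|_{L^4(I)}\le C\delta^{1/8}|q_0|_{L^2}$.

In general $q$ is given by Duhamel's formula, and $f_1$ is handled by Minkowski's inequality. By duality,
\[
\Big|\int_{t_0}^t\mathcal U(s)^{-1}f_2(s)\dd s\Big|_{L^2}\le C\delta^{1/8}\|f_2\|_{L^{4/3}(I)} .
\]
So $f_2\mapsto\int_I\mathcal U(t)\mathcal U(s)^{-1}f_2(s)\dd s$ maps $L^{4/3}$ to $L^4$ with norm at most $C\delta^{1/4}$. The Christ-Kiselev lemma \cite{CK} states that if an integral operator is bounded from $L^p_t$ to $L^r_t$, with values in Banach spaces and $p<r$, then its restriction to $s<t$ is bounded, with norm larger by at most a factor $C(p,r)$. This proves \eqref{str}.
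\end{proof}

\subsection{Moving frames}
The following choice of frame is that of \cite{CSU}, with the holonomy spread along the circle as in \cite{RRS}.

\begin{lemma}\label{lem:frame}
There is $c_*=c_*(N)>0$ with the following property. Let $v:I\times M\to N$ be regular, and suppose that $\int_Im\dd t\le c_*$, where
\[
m(t):=\int_M\big(|\partial_xv|^3+|\partial_xv|\,|\partial_tv-JD_x\partial_xv|\big)\dd x .
\]
Then there is a regular unitary frame $e(t,x):\C^n\to T_{v(t,x)}N$ in which
\[
D_x=\partial_x+B(t),\qquad D_t=\partial_t+A(t,x),
\]
with $B$ as in Lemma \ref{lem:L4} and $|A|\le C(|\partial_xv|^2+m)$.
\end{lemma}

\begin{proof}
Define $e(t,0)$ by solving $D_te=\frac12S(\partial_xv,\partial_xv)e$ along $x=0$, starting from a unitary frame. Extend it to $x\in\R$ by $D_xe=0$. Both operations preserve unitarity. Write $D_te=eA$ and $A_0=\frac12e^{-1}S(\partial_xv,\partial_xv)e$. Then $\partial_xA=e^{-1}R(\partial_xv,\partial_tv)e$. By the symmetry of $S$,
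\[
R(\partial_xv,JD_x\partial_xv)=\tfrac12D_x\big(S(\partial_xv,\partial_xv)\big)-\tfrac12(\nabla_{\partial_xv}S)(\partial_xv,\partial_xv).
\]
Since $A=A_0$ at $x=0$, integration gives $|A-A_0|\le Cm$, for all $x$ if $M=\R$ and for $x\in[0,2\pi]$ if $M=\T$. On the line this proves the lemma, with $B=0$.

On the circle, $e(t,x+2\pi)=e(t,x)H(t)$ with $H(t)$ unitary. Differentiating in $t$ gives $H^{-1}\dot H=(A-A_0)(t,2\pi)$, whence $|\dot H|\le Cm$. At the initial time, some point of the unit circle is at distance at least $1/n$ from the spectrum of $H^{-1}$. If $c_*$ is small, this distance stays above $1/(2n)$ on $I$. Cutting the logarithm along the ray through that point, we obtain a skew-Hermitian $B=(2\pi)^{-1}\log H^{-1}$ with $|B|\le1$ and $|\dot B|\le Cm$. The frame $e\exp(xB)$ is periodic and has the stated properties.
\end{proof}

\subsection{Differences and regular approximations}
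For $p,p'\in N$ close to each other, define
\begin{equation}\label{F}
F(p,p')=\zeta-\tfrac16JR(\zeta,J\zeta)\zeta\in T_pN,\qquad\zeta=\exp_p^{-1}p' .
\end{equation}
We denote by $\nabla F=(\nabla_1F,\nabla_2F)$ its covariant derivative on $N\times N$, and by
\[
\Theta(Y,Y')=\nabla F(JY,JY')-J\nabla F(Y,Y')
\]
the defect of complex linearity. The next lemma is proved in Appendix \ref{app}. The cubic term in \eqref{F} is chosen so that \ref{F4} holds.

\begin{lemma}\label{lem:F}
There is $\varrho_0>0$ such that, for $\varrho=\dist(p,p')\le\varrho_0$:
\begin{enumerate}[label=(\roman*)]
\item\label{F1} $F(p,p')=p'-p+O(\varrho^2)$ in $\R^\nu$, and $\varrho/2\le|F|\le2\varrho$;
\item\label{F2} $\nabla_1F=-\id+O(\varrho^2)$, $\nabla^2F=O(\varrho)$ and $\nabla_2F(X(p'))=X(p)+O(\varrho)$;
\item\label{F3} $\Theta=O(\varrho^2)$ and $\nabla\Theta=O(\varrho)$;
\item\label{F4} $\nabla_2^2F(Y,JY)=O(\varrho^2|Y|^2)$ for $Y\in T_{p'}N$.
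\end{enumerate}
\end{lemma}

Let $u$ be any weak solution on $[0,T]$ with energy at most $E_*$, and let $0<\eps\le1$. With $y_{j,k}=x+j2^{-k}\eps$, set
\[
Q_k(f;x)=\Big(\sum_{-2^k<j\le2^k}|f(y_{j,k})-f(y_{j-1,k})|^2\Big)^{1/2},
\]
and
\[
h_\eps(t,x)=\frac1\eps\sum_{k\ge0}Q_k(u(t);x),\qquad\gamma(\eps)=\frac{[\delta_\eps u]}{\eps}.
\]
Every point $y_{j,k}$ is reached from $x$ by at most one step of each dyadic length. Also, $Q_k(u(t);x)\le(2^{-k}\eps)^{1/2}|\partial_xu(t)|_{L^2}$. Therefore
\begin{equation}\label{osc}
\sup_{|y-x|\le\eps}|u(t,y)-u(t,x)|\le\eps h_\eps(t,x)\le C\eps^{1/2}.
\end{equation}
By Minkowski's inequality, the $L^2$ and $L^4$ norms of $Q_k(u;\cdot)$ are at most $2^{(k+1)/2}$ times those of $\delta_{2^{-k}\eps}u$. This gives
\begin{equation}\label{hnorm}
|h_\eps(t)|_{L^2}\le C,\qquad[h_\eps]\le C\sum_{k\ge0}2^{-k/2}\gamma(2^{-k}\eps).
\end{equation}

The following proposition is proved in Section \ref{sec:apriori}. It does not assume \eqref{crit}.

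\begin{proposition}\label{pro:reg}
There is $\eps_0=\eps_0(N,E_*)>0$ such that, for $\eps\le\eps_0$ and $h=h_\eps$, the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{Ra} There is a regular map $v:[0,T]\times M\to N$, with residual $r=\partial_tv-JD_x\partial_xv-X(v)$, such that almost everywhere
\[
|v-u|\le C\eps h,\qquad|\partial_xv|\le Ch,\qquad|r|\le C\eps(h+h^3).
\]
\item\label{Rb} For each $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$, there is a regular vector field $g$ along $v$ such that almost everywhere
\[
|g|\le C_\psi h,\qquad|g-\eps^{-1}\psi_\eps*u|\le C_\psi\eps h^2,\qquad|D_tg-JD_x^2g|\le C_\psi(h+h^3).
\]
\end{enumerate}
\end{proposition}

By \eqref{osc} we have $\eps h^2\le C$, so that $|\partial_tv-JD_x\partial_xv|\le|X(u)|+Ch$. The function $m$ of Lemma \ref{lem:frame} therefore obeys $m\le C(1+\int_Mh^3\dd x)\le C(1+|h|_{L^4}^2)$. For $|I|\le1$, it follows that
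\begin{equation}\label{m}
\int_Im\dd t\le C\big(|I|+|I|^{3/4}[h]^2\big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:uniq}}
In this proof, constants may also depend on $L$. It suffices to find $\delta_0>0$ and $C$ such that
\begin{equation}\label{short}
\sup_{t\in I}|u(t)-\tilde u(t)|_{L^2}\le C\eta,\qquad\eta:=|u(t_0)-\tilde u(t_0)|_{L^2},
\end{equation}
for every $I=[t_0,t_0+\delta]\subset[0,T]$ with $\delta\le\delta_0$. Iteration then gives \eqref{lip}. If $\eta$ exceeds a fixed small $\eta_0$, then \eqref{short} follows from \eqref{holder}. We therefore assume $\eta\le\eta_0$.

\smallskip
\emph{Step 1: the equation of the difference.}
Let $(v,r,h)$ and $(\tilde v,\tilde r,\tilde h)$ be associated with $u$ and $\tilde u$ by Proposition \ref{pro:reg}. Put $U=(v,\tilde v)$ and $\varrho=\dist(v,\tilde v)$. By \eqref{crit} and \eqref{hnorm},
\begin{equation}\label{Ux}
\|h\|_I+\|\tilde h\|_I+\|\partial_xU\|_I\le C .
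\end{equation}
By \eqref{holder}, $|\varrho(t)|_{L^2}\le C(\eta_0+\delta_0^{1/2}+\eps)$ on $I$. Since $\partial_xU$ is bounded in $L^2$, we get $\varrho\le\varrho_0$ on $I\times M$ once $\eta_0,\delta_0,\eps$ are small. We also have
\[
z:=\|\varrho\|_I\le C .
\]

The section $f=F(U)$ has modulus comparable to $\varrho$, and
\[
D_tf-JD_x^2f=\Theta(D_x\partial_xU)-J\nabla^2F(\partial_xU,\partial_xU)+\nabla F\big(X(v)+r,X(\tilde v)+\tilde r\big).
\]
The first term on the right equals $D_x(\Theta\,\partial_xU)-(\nabla_{\partial_xU}\Theta)\partial_xU$. By \eqref{m}, $\int_Im\dd t\le C\delta^{3/4}$, so Lemma \ref{lem:frame} applies to $v$ if $\delta_0$ is small. Let $q$ and $w$ be the coordinates of $f$ and $\Theta\,\partial_xU$ in that frame. Lemma \ref{lem:F} gives
\begin{equation}\label{diff}
\mathcal L_Bq=f_1+f_2+(\partial_x+B)w,
\end{equation}
where
\begin{gather*}
|f_1|\le C(1+m)\varrho+C\eps(h+\tilde h),\qquad|f_2|\le C\varrho|\partial_xU|^2+C\eps(h^3+\tilde h^3),\\
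|w|\le C\varrho^2|\partial_xU|,\qquad|\partial_xq|\le C(|\partial_xU|+\varrho).
\end{gather*}
H\"older's inequality and \eqref{Ux} yield
\begin{gather*}
\int_I|f_1|_{L^2}\dd t+\delta^{1/8}\|f_2\|_{L^{4/3}(I)}\le C(\delta^{1/2}z+\eps),\\
\delta^{1/8}\|w\|_{L^{4/3}(I)}\le C\delta^{1/2}z^2,\qquad\|\partial_xq\|_I\le C.
\end{gather*}

\smallskip
\emph{Step 2: conclusion.}
The last term of \eqref{diff} loses a derivative, but it is quadratic in the difference. For $\lambda>0$, convolution with $\phi_\lambda$ commutes with $\mathcal L_B$. We apply Lemma \ref{lem:L4} to $\phi_\lambda*q$, and use $\|q-\phi_\lambda*q\|_I\le\lambda\|\partial_xq\|_I$. We obtain
\[
z\le C\Big(\eta+\eps+\delta^{1/2}z+\delta^{1/2}(1+\lambda^{-1})z^2+\lambda\Big).
\]
If $z>0$, we choose $\lambda=\delta^{1/4}z$. As $z\le C$, this gives $z\le C(\eta+\eps)+C\delta^{1/4}z$. For $\delta_0$ small, independently of $\eps$, we conclude that $z\le C(\eta+\eps)$. Since $|v-u|_{L^2}+|\tilde v-\tilde u|_{L^2}\le C\eps$, letting $\eps\to0$ proves \eqref{short}.\hfill\qed

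\section{A priori estimates}\label{sec:apriori}
This section proves Proposition \ref{pro:reg}. We write $\Lambda=\eps h_\eps(t,x)$, which is at most $C\eps^{1/2}$ by \eqref{osc}. Constants may depend on the kernel $\psi$.

\subsection{The centre of mass}
For $\psi\in C_c^\infty(-1,1)$ and $p$ near $u(t,x)$, set
\[
G_\psi(t,x,p)=\int\psi_\eps(x-y)F(p,u(t,y))\dd y\in T_pN,\qquad\bar\psi=\int\psi .
\]
This is smooth in $(x,p)$. Applying \eqref{chain} to $F(p,\cdot)$ and to its derivatives in $p$, cut off away from $p$, we see that $G_\psi$ and all its derivatives in $(x,p)$ are locally Lipschitz in $t$. They are differentiable in $t$, for all $(x,p)$, at every Lebesgue point of $t\mapsto\partial_xu(t)\in L^2$. The computations below are made at such times.

Consider normal coordinates on a ball of small fixed radius around $u(t,x)$. By Lemma \ref{lem:F}, if $\eps$ is small, the differential of $p\mapsto G_\phi(t,x,p)$ is within $1/2$ of $-\id$ there. Its value at the centre is $O(\Lambda)$. By the contraction principle, there is a unique point $v=v(t,x)$ in the ball with
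\[
G_\phi(t,x,v(t,x))=0,
\]
and $|v-u|\le C\Lambda$. The implicit function theorem shows that $v$ is regular.

We have $\dist(v(t,x),u(t,y))\le C\Lambda$ for $|y-x|\le\eps$. By Lemma \ref{lem:F}\ref{F1}-\ref{F2} and $\int\psi'=0$, the following bounds hold at $p=v$:
\begin{equation}\label{G}
\begin{aligned}
&\partial_x^jG_\psi=O(\Lambda\eps^{-j})\quad(j\le2),&\qquad&\nabla_1G_\psi=-\bar\psi\id+O(\Lambda^2),\\
&\partial_x\nabla_1G_\psi=O(\Lambda^2\eps^{-1}),&&\nabla_1^2G_\psi=O(\Lambda).
\end{aligned}
\end{equation}
Here $\nabla_1$ is the derivative in $p$. The field $g_\psi(t,x)=G_\psi(t,x,v(t,x))$ satisfies
\begin{equation}\label{Dg}
\begin{aligned}
D_tg_\psi&=\partial_tG_\psi+\nabla_1G_\psi\,\partial_tv,\qquad D_xg_\psi=\partial_xG_\psi+\nabla_1G_\psi\,\partial_xv,\\
D_x^2g_\psi&=\partial_x^2G_\psi+2\partial_x\nabla_1G_\psi\,\partial_xv+\nabla_1^2G_\psi(\partial_xv,\partial_xv)+\nabla_1G_\psi\,D_x\partial_xv .
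\end{aligned}
\end{equation}
Since $g_\phi=0$ and $\nabla_1G_\phi$ has a bounded inverse, we deduce
\begin{equation}\label{vx}
|\partial_xv|\le C\Lambda\eps^{-1},\qquad|D_x\partial_xv|\le C\Lambda\eps^{-2}.
\end{equation}

\subsection{The error term}

\begin{lemma}\label{lem:err}
At $p=v(t,x)$ we have
\[
\partial_tG_\psi-J\partial_x^2G_\psi=\bar\psi X(v)+O\big(\eps(h+h^3)\big).
\]
\end{lemma}

\begin{proof}
For fixed $p$, we have $\nabla_2F(J\partial_yu)=J\partial_y(F(p,u))+\Theta(0,\partial_yu)$. Hence \eqref{chain} gives
\begin{align*}
\partial_tG_\psi-J\partial_x^2G_\psi&=\frac1{\eps^2}\int\psi'\Big(\frac{x-y}\eps\Big)\Theta(0,\partial_yu)\dd y\\
&\quad-\int\psi_\eps(x-y)\nabla_2^2F(\partial_yu,J\partial_yu)\dd y+\int\psi_\eps(x-y)\nabla_2F(X(u))\dd y\\
&=:I_1+I_2+I_3,
\end{align*}
where the tensors are evaluated at $(p,u(t,y))$. By Lemma \ref{lem:F}\ref{F4} and the energy bound, $|I_2|\le C\Lambda^2\eps^{-1}$. By Lemma \ref{lem:F}\ref{F2}, $I_3=\bar\psi X(v)+O(\Lambda)$.

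We estimate $I_1$ as a Young integral \cite{Yo}. Write $\eps^2I_1=\int_{x-\eps}^{x+\eps}\alpha\,\partial_yu\dd y$, with the continuous matrix function
\[
\alpha(y)=\psi'\Big(\frac{x-y}\eps\Big)\,\Theta_{(p,u(y))}\big(0,P(u(y))\,\cdot\,\big).
\]
By Lemma \ref{lem:F}\ref{F3},
\[
|\alpha|\le C\Lambda^2,\qquad|\alpha(y)-\alpha(y')|\le C\Lambda^2\eps^{-1}|y-y'|+C\Lambda|u(y)-u(y')| .
\]
Thus $Q_k(\alpha;x)\le C\Lambda^2$ for every $k$. The Riemann sums
\[
\Sigma_k=\sum_{-2^k<j\le2^k}\alpha(y_{j-1,k})\big(u(y_{j,k})-u(y_{j-1,k})\big)
\]
converge to $\eps^2I_1$, and $|\Sigma_0|\le C\Lambda^3$. Each interval of level $k-1$ contributes to $\Sigma_k-\Sigma_{k-1}$ the increment of $\alpha$ on its left half times the increment of $u$ on its right half. So $|\Sigma_k-\Sigma_{k-1}|\le Q_k(\alpha;x)Q_k(u;x)$, and summation gives $|I_1|\le C\Lambda^3\eps^{-2}$.

Finally, $\Lambda^3\eps^{-2}+\Lambda^2\eps^{-1}+\Lambda=\eps(h^3+h^2+h)\le2\eps(h+h^3)$.
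\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:reg}]
Insert $\partial_tv=JD_x\partial_xv+X(v)+r$ in \eqref{Dg}, and use Lemma \ref{lem:err}. The leading part $-\bar\psi\id$ of $\nabla_1G_\psi$ commutes with $J$, and it cancels the term $\bar\psi X(v)$. By \eqref{G} and \eqref{vx}, the other terms not involving $r$ are $O(\Lambda^3\eps^{-2}+\Lambda^2)$. We arrive at
\begin{equation}\label{master}
D_tg_\psi-JD_x^2g_\psi=\nabla_1G_\psi\,r+O\big(\eps(h+h^3)\big).
\end{equation}

For $\psi=\phi$, the left side vanishes, so that $|r|\le C\eps(h+h^3)$. Together with \eqref{vx}, this proves \ref{Ra}.

If $\bar\psi=0$, take $g=g_\psi/\eps$. The first bound in \ref{Rb} is contained in \eqref{G}. The second follows from Lemma \ref{lem:F}\ref{F1} and $\bar\psi=0$. The third follows from \eqref{master} and the bound on $r$.
\end{proof}

\section{Bootstrap}\label{sec:boot}
We now show that the hypothesis \eqref{crit} always holds.

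\begin{theorem}\label{thm:boot}
Every weak solution on $[0,T]$ with energy at most $E_*$ satisfies
\[
[\partial_xu]\le C(N,V,E_*).
\]
\end{theorem}

\subsection{Estimate at one scale}
We have $|\delta_\eps u|_{L^2}\le C\eps$ and $|\delta_\eps u|_{L^\infty}\le C\eps^{1/2}$. Interpolating, and then using \eqref{hnorm}, we get the rough bounds
\begin{equation}\label{rough}
\gamma(\eps)\le C\eps^{-1/4},\qquad K(\eps):=1+[h_\eps]\le C\eps^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:scale}
If $\psi\in C_c^\infty(-1,1)$, $\int\psi=0$ and $\eps\le\eps_0$, then
\[
\eps^{-1}[\psi_\eps*u]\le C_\psi K(\eps)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $v,g$ be given by Proposition \ref{pro:reg}. Put $K=K(\eps)$ and $\delta_*=cK^{-6}$, with $0<c\le1$. If $|I|\le\delta_*$, then \eqref{m} gives $\int_Im\dd t\le Cc^{3/4}$. We fix $c$ so small that Lemma \ref{lem:frame} applies on every such $I$. The coordinates $q$ of $g$ in the resulting frame satisfy
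\[
|q|\le Ch,\qquad|\mathcal L_Bq|\le C(1+m)h+Ch^3 .
\]
By Lemma \ref{lem:L4} and the first bound in \eqref{hnorm},
\[
\|g\|_I\le C\big(1+|I|^{1/8}\|h\|_{L^4(I)}^3\big)\le C\big(1+|I|^{1/2}K^3\big)\le C .
\]
Thus $\|g\|^4_{L^4(I)}\le C|I|^{1/2}$ whenever $|I|\le\delta_*$. This bound does not involve the frame.

An interval with $\delta_*<|I|\le1$ is the union of at most $2|I|/\delta_*$ such intervals, so that $\|g\|^4_{L^4(I)}\le C|I|\delta_*^{-1/2}$. Altogether,
\[
[g]\le C\delta_*^{-1/8}\le CK^{3/4}.
\]
Lastly, $|g-\eps^{-1}\psi_\eps*u|\le C\eps h^2\le C\eps^{1/2}h$, and $\eps^{1/2}[h]\le C$ by \eqref{rough}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:boot}}
The kernels $\phi'$ and $\theta=\phi_{1/2}-\phi$ have mean zero, and
\[
u=\phi_\eps*u+\sum_{k\ge0}\theta_{2^{-k}\eps}*u,\qquad\eps\,\partial_x(\phi_\eps*u)=(\phi')_\eps*u .
\]
The norm $[\,\cdot\,]$ is invariant under translations in $x$. Hence, by Lemma \ref{lem:scale}, for every $\eps\le\eps_0$,
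\begin{equation}\label{rec}
\gamma(\eps)\le\frac1\eps[(\phi')_\eps*u]+\frac2\eps\sum_{k\ge0}[\theta_{2^{-k}\eps}*u]\le C\sum_{k\ge0}2^{-k}K(2^{-k}\eps)^{3/4}.
\end{equation}

Fix $\eps\le\eps_0$ and set
\[
\gamma_*=1+\sup_{j\ge0}2^{-j/4}\gamma(2^{-j}\eps).
\]
This number is finite by \eqref{rough}. From \eqref{hnorm},
\[
K(2^{-j}\eps)\le1+C\sum_{k\ge0}2^{-k/2}2^{(j+k)/4}\gamma_*\le C2^{j/4}\gamma_* .
\]
Applying \eqref{rec} at the scale $2^{-j}\eps$, we find $\gamma(2^{-j}\eps)\le C2^{3j/16}\gamma_*^{3/4}$. Therefore $\gamma_*\le C\gamma_*^{3/4}$, and so $\gamma_*\le C$ with $C$ independent of $\eps$.

In particular $[\delta_\eps u/\eps]\le C$ for all $\eps\le\eps_0$. Since $\delta_\eps u/\eps\to\partial_xu$ in distributions, the theorem follows by weak lower semicontinuity.\hfill\qed

\section{Convergence of discrete approximations}\label{sec:conv}

\subsection{Compactness and identification of the limit}
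We adapt the construction of \cite{SSB} to a general target. Let $a>0$, with $2\pi/a\in\mathbb N$ if $M=\T$. Denote by $\partial^\pm$ the forward and backward difference quotients on the lattice of mesh $a$. The spin chain is
\begin{equation}\label{spin}
\dot u_j=\JJ(u_j)\big(\partial^-\partial^+u_j-\nabla V(u_j)\big),\qquad u_j(0)=u_0(aj).
\end{equation}
After a smooth extension of the coefficients, this is a locally Lipschitz differential equation in $(u_j(0))_j+\ell^2$. Each $u_j$ stays in $N$, because the right side is tangent to $N$. As $\JJ$ is antisymmetric, the energy
\[
E_a=a\sum_j\Big(\frac12|\partial^+u_j|^2+V(u_j)\Big)
\]
is conserved, and the solution exists for all $t\in\R$. Jensen's inequality and $\sqrt{V(u_0)}\in H^1$ give $\limsup_{a\to0}E_a\le E(u_0)$.

We rewrite \eqref{spin} as
\begin{equation}\label{spin2}
\dot u_j=\partial^-\big(\JJ(u_j)\partial^+u_j\big)-\mu_j+X(u_j),\qquad\mu_j=\big(\partial^-\JJ(u_j)\big)\partial^-u_j .
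\end{equation}
Here $a\sum_j|\mu_j|\le C$. Moreover, $\mu_j$ is almost normal to $N$. Indeed, differentiating $\JJ(\sigma)\sigma'$ along a geodesic $\sigma$ and using $\nabla J=0$, we find
\begin{equation}\label{normal}
P(p)\big(\mathrm d\JJ_p(Y)\big)Y=0,\qquad Y\in T_pN .
\end{equation}
The normal part of $\partial^-u_j$ at $u_j$ is $O(a|\partial^-u_j|^2)$, so Taylor's formula gives
\begin{equation}\label{tang}
|P(u_j)\mu_j|\le Ca|\partial^-u_j|^3\le Ca^{1/2}|\partial^-u_j|^2 .
\end{equation}

Let $u^a$ be the piecewise affine interpolant. Then $\partial_xu^a$ is bounded in $L^\infty_tL^2_x$, and $\partial_tu^a$ is bounded in $L^\infty_tH^{-1}_x$ by \eqref{spin2}. The maps $u^a$ are therefore equicontinuous. Along a subsequence they converge locally uniformly to a map $u:\R\times M\to N$, with $u(0)=u_0$ and
\begin{equation}\label{ineq}
E(u(t))\le E(u_0),\qquad t\in\R .
\end{equation}
We may also assume that the measures with masses $a\mu_j(t)\dd t$ at the points $aj$ converge weakly to a measure $\mu=\mu_t\dd t$, where $\mu_t$ has bounded total variation. By \eqref{tang} and local uniform convergence, $P(u)\mu=0$. Passing to the limit in \eqref{spin2} gives
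\[
\partial_tu=\partial_x\big(\JJ(u)\partial_xu\big)-\mu+X(u)\qquad\text{in }L^\infty_tH^{-1}_x .
\]
The chain rule, applied to the nearest point projection onto $N$, shows that $\partial_tu=P(u)\partial_tu$. Multiplying the last equation by $P(u)$ and using \eqref{normal}, we obtain \eqref{weak}. Thus $u$ is a global weak solution.

\subsection{End of the proof of Theorem \ref{thm:main}}
If $u$ is a weak solution, then $t\mapsto u(-t)$ is a weak solution for the K\"ahler manifold $(N,-J)$. All the preceding results therefore hold in both directions of time.

\smallskip
\emph{Step 1: uniqueness.}
By Theorem \ref{thm:boot}, any two weak solutions satisfy \eqref{crit}, with $L$ depending only on $N$, $V$ and a bound for their energies. Theorem \ref{thm:uniq} gives \ref{P1}. In view of \eqref{ineq}, the same two theorems give \ref{P3} and the first part of \ref{P4}.

\smallskip
\emph{Step 2: conservation of energy.}
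Let $s,t\in\R$. By uniqueness, $u(s+\cdot)$ is the solution constructed above from the datum $u(s)$. Hence $E(u(t))\le E(u(s))$ by \eqref{ineq}. Exchanging $s$ and $t$ gives equality.

\smallskip
\emph{Step 3: continuity.}
Let $|u_0^k-u_0|_{H^1}\to0$ and $t_k\to t$. Since $\sqrt V$ is Lipschitz, $E(u^k_0)\to E(u_0)$. By \eqref{lip} and \eqref{holder}, $u^k(t_k)-u(t)\to0$ in $L^2$. So the potential energies converge, and $\partial_xu^k(t_k)\to\partial_xu(t)$ weakly in $L^2$. By Step 2 the total energies converge as well, and the convergence of the derivatives is therefore strong. Taking $u_0^k=u_0$ completes \ref{P2}. The general case then completes \ref{P4}.

\smallskip
\emph{Step 4: the spin chain.}
By \ref{P1}, the family $u^a$ has only one limit point, so it converges. At each time $t$, both parts of $E_a$ are lower semicontinuous as $a\to0$, while $\limsup E_a\le E(u_0)=E(u(t))$. Hence $|\partial_xu^a(t)|_{L^2}\to|\partial_xu(t)|_{L^2}$, which proves \ref{P5}.\hfill\qed

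\appendix
\section{Appendix: computation of some curvature terms}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:F}]
Item \ref{F1} follows from $\exp_p\zeta=p+\zeta+O(|\zeta|^2)$ in $\R^\nu$.

\smallskip
\emph{Proof of \ref{F2} and \ref{F3}.}
Take normal coordinates at any point of $N$, with Christoffel symbols $\Gamma$. Then
\[
\exp_p\zeta=p+\zeta-\tfrac12\Gamma_p(\zeta,\zeta)+O(|\zeta|^3),\qquad\Gamma_p=O(|p|),
\]
so that $F(p,p')=p'-p+O(|p|^3+|p'|^3)$. Both $F$ and $\Gamma$ vanish at the origin. Hence, on the diagonal of $N\times N$,
\[
\nabla F(Y,Y')=Y'-Y,\qquad\nabla^2F=0 .
\]
Since $\id$ and $J$ are parallel, the tensors $\nabla_1F+\id$ and $\Theta$ vanish on the diagonal together with their first covariant derivatives. The section $\nabla_2F(X(p'))-X(p)$ also vanishes there. Taylor's formula and compactness give the claims.

\smallskip
\emph{Proof of \ref{F4}.}
Fix $p$ and use $\zeta$ as a normal coordinate. Then $J=J(p)+O(|\zeta|^2)$, and for vectors $Y,Z$ of bounded length,
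\[
\Gamma_\zeta(Y,Z)=\tfrac13\big(R(\zeta,Y)Z+R(\zeta,Z)Y\big)+O(|\zeta|^2),
\]
with $R$ evaluated at $p$. We have $F=\zeta-\frac16W(\zeta)$, where $W(\zeta)=JS(\zeta,\zeta)\zeta$. Therefore
\[
\nabla_2^2F(Y,Z)=-\tfrac16\,\mathrm d^2W(Y,Z)-\Gamma_\zeta(Y,Z)+O(|\zeta|^2).
\]
By the symmetry of $S$,
\[
\mathrm d^2W(Y,Z)=2J\big(S(Y,Z)\zeta+S(\zeta,Y)Z+S(\zeta,Z)Y\big).
\]
Take $Z=JY$, and put $\Xi=R(\zeta,Y)JY+R(\zeta,JY)Y$. We have $S(Y,JY)=0$ and $S(\zeta,JY)=-R(\zeta,Y)$, and the curvature commutes with $J$. It follows that $\mathrm d^2W(Y,JY)=-2\Xi$, while $\Gamma_\zeta(Y,JY)=\frac13\Xi+O(|\zeta|^2)$. Thus
\[
\nabla_2^2F(Y,JY)=\tfrac13\Xi-\tfrac13\Xi+O(|\zeta|^2)=O(\varrho^2),
\]
and \ref{F4} follows by homogeneity in $Y$.
\end{proof}

\end{document}
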